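\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[totalwidth=15.75cm,totalheight=22.275cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\newcommand{\eps}{\varepsilon}
\renewcommand{\theta}{\vartheta}
\renewcommand{\phi}{\varphi}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title{Eremenko's conjecture fails explicitly and persistently}
\author{Claude}
\date{Autonomous unpublished manuscript}
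\subjclass[2020]{Primary 37F10, Secondary 30D05, 30E10, 54H05.}

\begin{document}

\begin{abstract}
We give a closed formula for a transcendental entire function whose escaping set has singleton components, and hence an explicit counterexample to Eremenko's conjecture. The points at which the conjecture does hold for this function form a non-Borel set. We also show that both properties can persist under all small perturbations of any prescribed rate of growth. Consequently the conjecture is not even true for almost every entire function, in the sense of prevalence.
\end{abstract}

\maketitle

\section{Introduction}
The \emph{escaping set} of a transcendental entire function $f$ is
\[ I(f) := \{z\in\C\colon f^n(z)\to\infty \text{ as } n\to\infty\}, \]
where $f^n$ is the $n$-th iterate. Write $E(f)$ for the union of the unbounded connected components of $I(f)$. \emph{Eremenko's conjecture} \cite[p.~343]{eremenko} asserts that $E(f)=I(f)$; we refer to \cite{survey} for its history. It holds when the postsingular set is bounded \cite{rempe07}, and for functions of finite order with bounded singular set \cite{rrrs}.

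Mart\'i-Pete, Rempe and Waterman \cite{mrw} disproved the conjecture by showing that any non-separating plane continuum can be a component of an escaping set; see also \cite{mrw26}. The functions in \cite{mrw} are limits of infinitely many successive approximations, with rapidly decreasing errors. They are not given by a formula, and the construction does not show that the failure survives a perturbation. So one might still hope that the conjecture is true for all functions that can be written down, or for almost all functions.

One might also hope to describe the points at which it holds. By a theorem of Rippon and Stallard \cite{rs05}, the \emph{fast escaping set} $A(f)$ satisfies
\[ A(f)\subset E(f)\subset I(f). \]
The two outer sets are of low Borel complexity: $A(f)$ is $F_{\sigma}$, while $I(f)$ is $F_{\sigma\delta}$ and, as Rempe \cite{sigma} proved, never $F_{\sigma}$. Each individual component of $I(f)$ is relatively closed, and hence also $F_{\sigma\delta}$. We are led to ask the following.

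\begin{question}\label{qu:main}
Is there an explicit counterexample to Eremenko's conjecture? Can the failure of the conjecture persist under perturbation? Is $E(f)$ always a Borel set?
\end{question}

We do not know of an earlier answer to any of these three questions. A single formula settles all of them.

\begin{thm}\label{thm:explicit}
Define entire functions $\rho$ and $f$ by
\begin{align*}
 \rho(z) &:= \int_0^z \exp\bigl((z+1000)(\sin 2\pi z-\cos 2\pi z)\,e^{2\pi i t}\bigr)\,dt,\\
 f(z) &:= 1+1000\,\bigl(\rho(z)^2-1\bigr)\bigl(z-\rho(z)+i\rho(z)^3\bigr).
\end{align*}
If $a\in\C$ and $\abs{a}\leq 1/50$, then $F:=f+a$ is transcendental and has the following properties.
\begin{enumerate}[(a)]
 \item There is a closed set $\Gamma\subset\C$, homeomorphic to $\R$, such that $\{z\}$ is a connected component of $I(F)$ for every $z\in\Gamma$ outside a set of Hausdorff dimension zero.\label{item:singletons}
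 \item The set $E(F)$ is not Borel. Neither is the set of points that can be joined to infinity by a curve in $I(F)$.\label{item:nonborel}
\end{enumerate}
\end{thm}

With $Q(z):=(z+1000)(\cos 2\pi z-\sin 2\pi z)$ and the exponential integral $\Ein(w):=\int_0^w (1-e^{-s})\,ds/s$, we have
\[ \rho(z)=z-\frac{1}{2\pi i}\Bigl(\Ein\bigl(Q(z)e^{2\pi i z}\bigr)-\Ein\bigl(Q(z)\bigr)\Bigr). \]
So $f$ is obtained from polynomials, $\exp$ and $\Ein$ by finitely many sums, products and compositions. In particular, Eremenko's conjecture fails for a solution of an algebraic differential equation.

If we do not insist on a formula, then we can allow perturbations that grow as fast as we wish.

\begin{thm}\label{thm:persistent}
Let $M\colon[0,\infty)\to[0,\infty)$ be continuous and non-decreasing. Then there is an entire function $f$ with the following property. If $g$ is any entire function with
\begin{equation}\label{eqn:perturbation}
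 \abs{g(z)}\leq M(\abs{z}) \text{ for all } z \quad\text{and}\quad \abs{g(z)}\leq 1/2 \text{ for } \abs{z}\leq 1,
\end{equation}
then $F:=f+g$ is transcendental and satisfies \ref{item:singletons} and~\ref{item:nonborel}.
\end{thm}

For example, let $M(r)=\exp(e^r)$. We obtain a single function $f$ such that, for every $g$ of finite order, $f+\eps g$ is a counterexample whenever $\abs{\eps}$ is sufficiently small. The theorem also implies that the counterexamples do not form a Haar null set; see Corollary~\ref{cor:haar}.

Two ideas in our proofs come from \cite{mrw}: the use of strips on which the function is nearly affine, and the isolation of an unbounded curve between non-escaping curves, after which it suffices to make some of its points return to a bounded set. The new ingredient is a way to control these returns by choosing the \emph{itinerary} of the curve, rather than by modifying the function. One approximation of fixed accuracy is then enough, and it accommodates uncountably many different curves at once. The coding of curves by itineraries goes back to Devaney and Krych \cite{devaneykrych}. The function $\rho$ approximately rounds $\re z$ to an integer. It is a variant of the classical function $\int_0^z\exp(-e^t)\,dt$, and encoding discrete processes in closed-form analytic maps is familiar from analogue computation \cite{koiranmoore}.

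\section{A criterion}
Both theorems will follow from one sufficient condition. Let $F$ be an entire function, and let $\Lambda\subset\Z$ have a least element $k_*$. Suppose that, for each $k\in\Lambda$, we are given an open vertical strip $H_k$ of finite width, a holomorphic map $\phi_k\colon H_k\to\C$ with $F\circ\phi_k=\operatorname{id}$, and a homeomorphism $h_k\colon\R\to\R$.

For $k,k'\in\Lambda$, write $k\to k'$ if $\{w\colon\abs{\re w-k'}\leq 3\}\subset H_k$. A \emph{block} is a finite sequence $b=(k_0,\dots,k_N)$ in $\Lambda$ such that
\[ k_*=k_0\leq k_1\leq\dots\leq k_N \quad\text{and}\quad k_0\to k_1\to\dots\to k_N\to k_*. \]
For such a block, set $h_b:=h_{k_N}\circ\dots\circ h_{k_0}$. We call these data a \emph{system of lanes} for $F$ if the following hold.
\begin{enumerate}[(L1)]
 \item $\abs{h_k(y)-h_k(y')}\geq 4\abs{y-y'}$ for all $k\in\Lambda$ and $y,y'\in\R$.\label{L1}
 \item $\abs{\phi_k(w)-k-ih_k^{-1}(\im w)}\leq 1/4$ for all $k\in\Lambda$ and $w\in H_k$.\label{L2}
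 \item There are $x^-,x^+\in\R$, with $1/4<k_*-x^-\leq 1$ and $1/4<x^+-k_*\leq 1$, such that the lines $x^{\pm}+i\R$ do not meet $I(F)$.\label{L3}
 \item The points $h_b^{-1}(0)$, where $b$ ranges over all blocks, are dense in $\R$.\label{L4}
\end{enumerate}

\begin{prop}\label{prop:criterion}
If $F$ has a system of lanes, then $F$ satisfies \ref{item:singletons} and~\ref{item:nonborel} of Theorem~\ref{thm:explicit}.
\end{prop}

Fix a system of lanes for the remainder of the section, and put
\[ S_k:=\{z\colon\abs{\re z-k}\leq 1\}. \]
By \ref{L2}, $\phi_k(H_k)\subset S_k$. Suppose that $k\to k'$ and $w\in S_{k'}$. The closed disc of radius $2$ around $w$ lies in $H_k$, and on this disc $\abs{\phi_k-\phi_k(w)}\leq 1$ by \ref{L1} and~\ref{L2}. Hence $\abs{\phi_k'(w)}\leq 1/2$ by Cauchy's estimate. As $S_{k'}$ is convex,
\begin{equation}\label{eqn:contraction}
 \abs{\phi_k(w)-\phi_k(w')}\leq \abs{w-w'}/2 \qquad\text{for } w,w'\in S_{k'}.
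\end{equation}

Given blocks $b_1,b_2,\dots$, let $(k_n)_{n\geq 0}$ be their concatenation and let $n_j$ be the total length of $b_1,\dots,b_j$. So $n_0=0$, $n_j\geq j$ and $k_{n_j}=k_*$. For $t\in\R$, set
\[ y_n(t):=h_{k_{n-1}}\circ\dots\circ h_{k_0}(t), \qquad w_n(t):=k_n+iy_n(t), \]
with $y_0(t)=t$. The map $\Phi_n:=\phi_{k_0}\circ\dots\circ\phi_{k_{n-1}}$ is defined on $S_{k_n}$, and has Lipschitz constant at most $2^{-n}$ there.

\begin{lem}\label{lem:curve}
For any sequence of blocks, there is a homeomorphism $\gamma$ from $\R$ onto a closed set $\Gamma\subset\C$ with the following properties.
\begin{enumerate}[(i)]
 \item $\abs{\gamma(t)-\Phi_n(w_n(t))}\leq 2^{-n-1}$ for all $t$ and $n$.\label{item:approx}
 \item $\gamma(t)\in I(F)$ if and only if $\abs{y_{n_j}(t)}\to\infty$ as $j\to\infty$.\label{item:escape}
 \item Every connected subset of $I(F)$ that meets $\Gamma$ is contained in $\Gamma$.\label{item:isolated}
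\end{enumerate}
\end{lem}
\begin{proof}
For $N\geq n$, let $z_{n,N}(t):=\phi_{k_n}\circ\dots\circ\phi_{k_{N-1}}(w_N(t))$, so that $z_{n,n}=w_n$. By \ref{L2}, $\abs{\phi_{k_N}(w_{N+1})-w_N}\leq 1/4$. So \eqref{eqn:contraction} gives $\abs{z_{n,N+1}-z_{n,N}}\leq 2^{n-N}/4$. As $N\to\infty$, the functions $z_{n,N}$ therefore converge uniformly to a continuous function $z_n$, with
\begin{equation}\label{eqn:shadow}
 z_n=\phi_{k_n}\circ z_{n+1} \quad\text{and}\quad \abs{z_n-w_n}\leq 1/2.
\end{equation}
Set $\gamma:=z_0$. Then $F^n\circ\gamma=z_n$, and \ref{item:approx} holds. If $\gamma(t)=\gamma(t')$, then $\abs{y_n(t)-y_n(t')}\leq 1$ for all $n$, and $t=t'$ by~\ref{L1}. Since $\gamma$ is also proper by \eqref{eqn:shadow}, it is a homeomorphism onto a closed set.

By \eqref{eqn:shadow}, $\gamma(t)$ escapes if and only if $\abs{k_n}+\abs{y_n(t)}\to\infty$. As $k_{n_j}=k_*$, this implies that $\abs{y_{n_j}(t)}\to\infty$. Conversely, suppose that $\abs{k_n}+\abs{y_n(t)}\leq C$ for infinitely many $n$. Let $B$ be the maximum of $\abs{h_k^{-1}(0)}$ over the finitely many $k\in\Lambda$ with $k\leq C$, and let $C':=\max\{C,2B\}$. By \ref{L1}, each of these maps $h_k^{-1}$ takes $[-C',C']$ into itself. Now consider one of the above values of $n$, and choose $j$ with $n_j\leq n<n_{j+1}$. Blocks are non-decreasing, so $k_{n_j},\dots,k_n\leq C$, and hence $\abs{y_{n_j}(t)}\leq C'$. This happens for infinitely many $j$, which proves~\ref{item:escape}.

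Finally, let $Y\subset I(F)$ be connected, with $\gamma(t_0)\in Y$. The set $Y_n:=F^n(Y)$ is a connected subset of $I(F)$ that contains $z_n(t_0)$, and $\abs{\re z_n(t_0)-k_n}\leq 1/4$ by \ref{L2}. So \ref{L3} shows that $Y_{n_j}\subset S_{k_*}$ for all $j$. If $Y_{n+1}\subset S_{k_{n+1}}$, then
\[ \{z\in Y_n\colon \phi_{k_n}(F(z))=z\} = Y_n\cap\phi_{k_n}(H_{k_n}) \]
is non-empty, closed and open in $Y_n$. Hence it equals $Y_n$, and in particular $Y_n\subset S_{k_n}$. By descending induction from the times $n_j$, this holds for all $n\geq 0$.

Thus, if $\zeta\in Y$ and $\zeta_n:=F^n(\zeta)$, then $\zeta_n=\phi_{k_n}(\zeta_{n+1})$ for all $n$. Define $t_N$ by $y_N(t_N)=\im\zeta_N$. By \ref{L1} and~\ref{L2},
\[ \abs{y_n(t_{N+1})-y_n(t_N)}\leq 4^{n-N}/4 \qquad\text{for } N\geq n. \]
So $t_N$ converges to some $t\in\R$ with $\abs{y_n(t)-\im\zeta_n}\leq 1/3$, and thus $\abs{\zeta_n-w_n(t)}\leq 1$, for all $n$. Since $\zeta=\Phi_n(\zeta_n)$, we have $\abs{\zeta-\Phi_n(w_n(t))}\leq 2^{-n}$. Therefore $\zeta=\gamma(t)$, which proves~\ref{item:isolated}.
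\end{proof}

For $j\geq 1$, consider the non-empty intervals
\[ O_j:=\{t\colon\abs{y_{n_j}(t)}<1\}\ \subset\ K_j:=\{t\colon\abs{y_{n_j}(t)}\leq j\}. \]
The first is open, the second is compact, and both depend only on $b_1,\dots,b_j$. By Lemma~\ref{lem:curve}~\ref{item:escape},
\begin{equation}\label{eqn:limsup}
 \limsup_{j\to\infty} O_j\ \subset\ Z:=\{t\colon\gamma(t)\notin I(F)\}\ \subset\ \limsup_{j\to\infty}K_j,
\end{equation}
where the limit superior consists of the points that belong to infinitely many of the sets. The next lemma says that these intervals can be placed wherever we like.

\begin{lem}\label{lem:steering}
Given blocks $b_1,\dots,b_{j-1}$ and a non-empty open interval $V$, there is a block $b_j$ for which $K_j\subset V$.
\end{lem}
\begin{proof}
Let $V'$ be a non-degenerate compact subinterval of the open interval $y_{n_{j-1}}(V)$. The strips $H_k$ have finite width, so there are only finitely many blocks of each length. Hence, by \ref{L4}, there are arbitrarily long blocks $b$ with $h_b^{-1}(0)\in V'$. If $b$ is sufficiently long, then $h_b^{-1}([-j,j])\subset y_{n_{j-1}}(V)$ by~\ref{L1}. Take $b_j:=b$.
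\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Let $(V_j)$ be a list of the open intervals with rational endpoints in which each occurs infinitely often. Choose blocks with $K_j\subset V_j$ for all $j$. By \eqref{eqn:limsup} and Baire's theorem, $Z$ is dense in $\R$. So the connected subsets of $\Gamma\cap I(F)$ are points. By Lemma~\ref{lem:curve}~\ref{item:isolated}, each of these points is a component of $I(F)$. Moreover, Lemma~\ref{lem:curve}~\ref{item:approx} shows that $\gamma(K_j)$ has diameter at most $(2j+1)2^{-j}$. Every positive power of this sequence is summable, so $\gamma(Z)$ has Hausdorff dimension zero by \eqref{eqn:limsup}. This proves~\ref{item:singletons}.

For \ref{item:nonborel}, recall that a \emph{tree} is a set $T\subset\N^{<\N}$ of finite sequences that is closed under taking initial segments. The trees form a compact metrisable space in the product topology. A tree is \emph{well-founded} if it has no infinite branch, and the set of well-founded trees is not Borel \cite[Theorem~27.1]{kechris}. We shall exhibit this set as a continuous preimage of each of the two sets in~\ref{item:nonborel}.

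Enumerate $\{1,-1\}\times\N^{<\N}$ as $(\eps_j,s_j)_{j\geq 1}$, in such a way that $(\eps,s')$ precedes $(\eps,s)$ whenever $s'$ is a proper initial segment of $s$. Given a tree $T$, write $i\prec j$ if $\eps_i=\eps_j$, $s_j\in T$ and $s_i$ is a proper initial segment of $s_j$. This relation is transitive. We choose blocks recursively such that $K_j\subset\eps_j\cdot(0,1)$ and, for $i<j$,
\begin{equation}\label{eqn:tree}
 K_j\subset O_i \ \text{ if } i\prec j, \qquad K_j\cap K_i=\emptyset \ \text{ otherwise}.
\end{equation}

To see that this is possible, suppose that $b_1,\dots,b_{j-1}$ have been chosen. Set $O:=O_l$, where $l$ is the largest index with $l\prec j$; if there is no such index, set $O:=\eps_j\cdot(0,1)$. Any other $i\prec j$ satisfies $i\prec l$, so $O\subset O_i$ whenever $i\prec j$. If $i<j$ and $i\not\prec j$, then the inductive hypothesis shows that $K_i$ is either disjoint from $O$ or a compact subset of $O$. These finitely many sets leave an open subinterval $V$ of $O$ uncovered, and we apply Lemma~\ref{lem:steering} to $V$.

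Fix an enumeration of all blocks, and always let $b_j$ be the first block with the required properties. Then $b_1,\dots,b_j$ depend only on which of $s_1,\dots,s_j$ belong to $T$. Let $\gamma_T$ be the resulting curve. By Lemma~\ref{lem:curve}~\ref{item:approx}, the map $T\mapsto\gamma_T(0)$ is continuous. Also $\gamma_T(0)\in I(F)$, as $0$ lies in none of the $K_j$.

If a point belongs to infinitely many $K_j$, then by \eqref{eqn:tree} the corresponding indices form a chain for $\prec$, and $T$ has an infinite branch. So if $T$ is well-founded, then $Z=\emptyset$ by \eqref{eqn:limsup}, and $\gamma_T(0)$ is joined to infinity by a curve in $I(F)$.

On the other hand, suppose that $T$ has an infinite branch. For each of the two signs, this branch yields a nested sequence $K_{j_1}\supset O_{j_1}\supset K_{j_2}\supset O_{j_2}\supset\dots$. By compactness and \eqref{eqn:limsup}, there are $t^-,t^+\in Z$ with $t^-<0<t^+$. By Lemma~\ref{lem:curve}~\ref{item:isolated}, the component of $I(F)$ containing $\gamma_T(0)$ lies in $\gamma_T([t^-,t^+])$. Hence $\gamma_T(0)\notin E(F)$, and \ref{item:nonborel} follows.
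\end{proof}

\section{Proof of the Theorems}
We begin by showing that the explicit function is nearly affine on each of the strips
\[ L_k:=\{z\colon\abs{\re z-k}\leq 1/40\}, \qquad k=-1,0,1,2,\dots. \]
Set $\lambda_k:=1000(k^2-1)$ and $\ell_k(z):=1+\lambda_k(z-k+ik^3)$.

\begin{lem}\label{lem:rounding}
The function $f$ from Theorem~\ref{thm:explicit} satisfies $\abs{f-\ell_k}\leq 1/1000$ on $L_k$, for every $k\geq -1$.
\end{lem}
\begin{proof}
Let $z=k+\eta+iy\in L_k$. Put $X:=k+\eta+1000$ and $R:=\abs{z+1000}$. Then $998\leq X\leq R\leq X+\abs{y}$, and each of $\abs{z}$, $\abs{k}$ and $\abs{z-k}$ is at most $R$. We have
\[ Q(z)=\sqrt{2}\,(X+iy)\cos(\alpha+2\pi iy), \qquad\text{where } \alpha:=2\pi\eta+\pi/4\in[\pi/5,3\pi/10]. \]
Note that $\cos\alpha$ and $\sin\alpha$ both exceed $0.58$, and that
\[ 0\leq y\sinh 2\pi y=\abs{y}\cosh 2\pi y-\abs{y}e^{-2\pi\abs{y}}, \qquad \abs{y}e^{-2\pi\abs{y}}\leq 1. \]
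Therefore
\[ \frac{\re Q(z)}{\sqrt{2}}=X\cos\alpha\cosh 2\pi y+y\sin\alpha\sinh 2\pi y\geq 0.57\,R\cosh 2\pi y, \]
while $\abs{Q(z)}\leq\sqrt{2}\,R\cosh 2\pi y$. If $t$ lies on the segment from $0$ to $z-k$, then $e^{2\pi it}$ has argument in $[-\pi/20,\pi/20]$ and modulus at least $e^{-2\pi\abs{y}}$. So
\[ \re\bigl(Q(z)e^{2\pi it}\bigr)\geq\frac{\sqrt{2}\,R}{2}\Bigl(0.57\cos\frac{\pi}{20}-\sin\frac{\pi}{20}\Bigr)\geq\frac{R}{4}. \]
The function $t\mapsto\exp(-Q(z)e^{2\pi it})$ is entire and has period $1$. Its integral over $[0,1]$ is $1$, as we see by expanding the outer exponential. Hence
\[ \abs{\rho(z)-k}=\left\lvert\int_0^{z-k}\exp\bigl(-Q(z)e^{2\pi it}\bigr)\,dt\right\rvert\leq Re^{-R/4}<1. \]

Now $f(z)=P(\rho(z))$ and $\ell_k(z)=P(k)$, where $P(r):=1+1000(r^2-1)(z-r+ir^3)$. For $\abs{r}\leq 2R$, we have $\abs{P'(r)}\leq 1000(36+65)R^4\leq R^6$. Thus $\abs{f(z)-\ell_k(z)}\leq R^7e^{-R/4}$, which is less than $1/1000$ because $R\geq 998$.
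\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
By Lemma~\ref{lem:rounding}, $F=f+a$ satisfies
\begin{equation}\label{eqn:affine}
 \abs{F-\ell_k}\leq 1/40 \quad\text{on } L_k, \text{ for all } k\geq -1.
\end{equation}
This is the only property of $F$ that we shall use.

Since $\lambda_{\pm1}=0$, the function $F$ maps $L_{-1}\cup L_1$ into the closed disc of radius $1/40$ around $1$, which lies in $L_1$. So all points of these two strips have bounded orbits. Also, $F$ is bounded on $L_1$ and unbounded on $L_0$, and hence is transcendental. We take $\Lambda:=\{0,2,3,4,\dots\}$. Then $k_*=0$, and \ref{L3} holds with $x^{\pm}=\pm1$.

For $k\in\Lambda$, we have $\abs{\lambda_k}\geq 1000$. Set
\[ H_k:=\{w\colon\abs{\re w-1}<\abs{\lambda_k}/100\} \quad\text{and}\quad h_k(y):=\lambda_k(y+k^3). \]
Clearly \ref{L1} holds. If $w\in H_k$, then $\ell_k^{-1}(w)$ is within $1/100$ of $k+ih_k^{-1}(\im w)$. So the closed disc of radius $1/100$ around $\ell_k^{-1}(w)$ lies in $L_k$, and on its boundary $\abs{\ell_k-w}\geq 10$. By \eqref{eqn:affine} and Rouch\'e's theorem, $F-w$ has exactly one zero $\phi_k(w)$ in this disc, counting multiplicity. The zero is simple and the disc varies continuously, so $\phi_k$ is holomorphic. It satisfies~\ref{L2}.

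It remains to check \ref{L4}. We have $0\to0$ and $0\to2$. If $k\geq 2$, then $k\to k'$ for all $k'\in\Lambda$ with $k'\leq k^2$. Set $\kappa_n:=2^{2^n}$. Then
\[ b=(\underbrace{0,\dots,0}_{p\text{ times}},\kappa_0,\kappa_1,\dots,\kappa_{N-1},k) \]
is a block whenever $p,N\geq 1$ and $\kappa_{N-1}\leq k\leq\kappa_N$. Let $\Pi_0:=1$ and $\Pi_n:=\lambda_{\kappa_0}\cdots\lambda_{\kappa_{n-1}}$. Since $h_k^{-1}(y)=y/\lambda_k-k^3$, we obtain
\begin{equation}\label{eqn:zero}
 h_b^{-1}(0)=-(-1000)^{-p}\Bigl(\sigma_{N-1}+\frac{k^3}{\Pi_N}\Bigr), \qquad\text{where } \sigma_N:=\sum_{n=0}^{N}\frac{\kappa_n^3}{\Pi_n}.
\end{equation}
Now $0<\Pi_n\leq 1000^n\kappa_0^2\cdots\kappa_{n-1}^2\leq 1000^n\kappa_n^2$, so $\sigma_N$ increases to infinity.

Given $D>\sigma_0$, choose $N$ with $\sigma_{N-1}<D\leq\sigma_N$. Let $k\in[\kappa_{N-1},\kappa_N]$ be the least integer for which $\sigma_{N-1}+k^3/\Pi_N\geq D$. We claim that
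\begin{equation}\label{eqn:close}
 D\leq\sigma_{N-1}+k^3/\Pi_N\leq(1+1/\kappa_{N-1})^3\,D.
\end{equation}
If $k=\kappa_{N-1}$, this holds because $k^3/\Pi_N\leq\sigma_{N-1}/\lambda_k\leq D/k$. Otherwise it follows from the minimality of $k$ and the bound $k/(k-1)\leq 1+1/\kappa_{N-1}$.

Let $t\in\R\setminus\{0\}$. We take $D=1000^p\abs{t}$, where $p\to\infty$ through those integers for which $-(-1)^p$ is the sign of $t$. Then $N\to\infty$, and \eqref{eqn:zero} and \eqref{eqn:close} show that $h_b^{-1}(0)\to t$. So \ref{L4} holds, and the theorem follows from Proposition~\ref{prop:criterion}.
\end{proof}

For the second theorem we use Arakelyan's theorem in the following form \cite{rosayrudin}.

\begin{thm}\label{thm:arakelyan}
Let $X\subset\C$ be closed. Suppose that $\C\setminus X$ has no bounded components and that, for every closed disc $\Delta$, the union of the bounded components of $\C\setminus(X\cup\Delta)$ is bounded. Then every function that is continuous on $X$ and holomorphic in its interior can be approximated uniformly on $X$ by entire functions.
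\end{thm}

Affine maps on strips do not withstand an unbounded perturbation. So we replace them by maps on narrowing domains, which grow fast enough to dominate $g$. The lines in \ref{L3} cannot be obtained in this way, since we need $F$ to be bounded on them. Instead we provide two Cantor sets of lines, in which each possible $g$ is cancelled on some line.

\begin{proof}[Proof of Theorem~\ref{thm:persistent}]
Let $\Lambda:=\{3,4,\dots\}$, and let $(q_k)_{k\geq 3}$ enumerate the rational numbers. We recursively define domains $G_k$, maps $\psi_k$ and homeomorphisms $h_k$, none of which depend on $g$. Set $c_k:=h_{k-1}\circ\dots\circ h_3(q_k)$, with $c_3=q_3$, and
\begin{gather*}
 M_k(s):=1+M(k+1+\abs{c_k}+s), \qquad \theta_k(y):=\frac{1}{16\,M_k(\abs{y-c_k}+1)}\leq\frac{1}{16},\\
 G_k:=\{z\colon\abs{\re z-k}<\theta_k(\im z)\}, \qquad W_k:=100\,(M_k(1)+k+5).
\end{gather*}
Let $v_k$ be the conformal map from the strip $\{u\colon\abs{\re u}<\pi/2\}$ onto $G_k$ with $v_k(0)=k+ic_k$ and $v_k'(0)>0$. By symmetry, $v_k(i\R)=k+i\R$. Both domains become Jordan domains when their two ends are added, and $v_k$ matches these ends. So, by Carath\'eodory's theorem, $v_k$ extends to a homeomorphism between their closures in $\C$. Define
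\[ \psi_k:=W_k\sin\circ\,v_k^{-1}\colon\overline{G_k}\to\C, \qquad\text{and}\qquad ih_k(y):=\psi_k(k+iy). \]
Then $h_k$ is an increasing homeomorphism of $\R$ with $h_k(c_k)=0$.

Koebe's one-quarter theorem gives
\begin{equation}\label{eqn:koebe}
 \abs{v_k'(u)}\leq 4\,\theta_k(\im v_k(u))\leq 1/4 \qquad\text{for } \abs{\re u}\leq 1/2.
\end{equation}
In particular $h_k'\geq 4W_k$, so \ref{L1} holds. For $u$ as in \eqref{eqn:koebe}, put $s:=\abs{\im v_k(u)-c_k}$. Integrating along the segment $[0,u]$, we find that $\abs{u}\geq 4\int_0^s M_k(r+1)\,dr$. If $s\geq 1$, this is at least $M_k(s)$. So, whatever the value of $s$,
\begin{equation}\label{eqn:dominate}
 1+M(\abs{v_k(u)})\leq M_k(s)\leq M_k(1)+\abs{u}.
\end{equation}

Let $\mathcal{K}$ be the set of entire functions satisfying \eqref{eqn:perturbation}. It is non-empty, and is compact and metrisable in the topology of locally uniform convergence. Hence it is a continuous image of the Cantor set \cite[Theorem~4.18]{kechris}. Choose Cantor sets $\mathcal{C}^-\subset[2,5/2]$ and $\mathcal{C}^+\subset[10/3,11/3]$, and a continuous map $x\mapsto g_x$ on their union that takes each of them onto $\mathcal{K}$. On the closed set
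\[ X:=\{z\colon\abs{z}\leq 1\}\ \cup\ \{z\colon\re z\in\mathcal{C}^-\cup\mathcal{C}^+\}\ \cup\ \bigcup_{k\geq 3}\overline{G_k}, \]
define
\[ \Psi(z):=\begin{cases} 0 & \text{if } \abs{z}\leq 1,\\ -g_{\re z}(z) & \text{if } \re z\in\mathcal{C}^-\cup\mathcal{C}^+,\\ \psi_k(z) & \text{if } z\in\overline{G_k}.\end{cases} \]
This function is continuous on $X$ and holomorphic in its interior.

Every $z\notin X$ can be joined to infinity by a path in $\C\setminus X$ on which the modulus is at least $\abs{z}-1$. Indeed, if $\abs{\re z-k}\leq 1/16$ for some $k\in\Lambda$, we first move horizontally away from $G_k$ until the real part is $k\pm 1/8$. We then move vertically away from the real axis. So Theorem~\ref{thm:arakelyan} applies, and there is an entire function $f$ with $\abs{f-\Psi}\leq 1/4$ on $X$.

Let $g\in\mathcal{K}$ and $F=f+g$. Then $F$ maps the closed unit disc into itself. Choose $x^{\pm}\in\mathcal{C}^{\pm}$ with $g_{x^{\pm}}=g$. We have $\abs{F}\leq 1/4$ on the lines $x^{\pm}+i\R$, so \ref{L3} holds with $k_*=3$.

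Set $H_k:=\{w\colon\abs{\re w}<k+5\}$. Given $w\in H_k$, let $u_0\in i\R$ be the point with $W_k\sin u_0=i\im w$. For $\abs{\eta}=1/2$, we have $\abs{\sin\eta}\geq 1-\sinh(1/2)$ and $\abs{\cos\eta-1}\leq\cosh(1/2)-1$. So, on the circle $\abs{u-u_0}=1/2$, the addition formula yields
\[ W_k\,\abs{\sin u-\sin u_0}\geq\frac{W_k}{3}\cosh\abs{u_0}. \]
On the same circle, by \eqref{eqn:dominate},
\begin{align*}
 \bigl\lvert F(v_k(u))-w-W_k(\sin u-\sin u_0)\bigr\rvert &\leq \bigl\lvert (F-\psi_k)(v_k(u))\bigr\rvert+\abs{\re w}\\
 &\leq M_k(1)+\abs{u}+k+5\leq\frac{3W_k}{100}\cosh\abs{u_0}.
\end{align*}
By Rouch\'e's theorem, $F\circ v_k-w$ has exactly one zero $u(w)$ inside the circle, counting multiplicity. As before, $\phi_k(w):=v_k(u(w))$ is holomorphic in $w$. Since $v_k(u_0)=k+ih_k^{-1}(\im w)$, property \ref{L2} follows from \eqref{eqn:koebe}. In particular $F$ is non-constant. Being bounded on a line, it is transcendental.

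Finally, $k\to k+1$ and $k\to 3$ for all $k\in\Lambda$. So $b=(3,4,\dots,N)$ is a block for every $N\geq 3$, and $h_b(q_N)=h_N(c_N)=0$. This proves \ref{L4}, and Proposition~\ref{prop:criterion} completes the proof.
\end{proof}

Let $\mathcal{O}$ be the space of all entire functions, with the topology of locally uniform convergence. A subset of $\mathcal{O}$ is \emph{Haar null} if it lies in a Borel set all of whose translates are null for some fixed Borel probability measure on $\mathcal{O}$. A property is said to hold for \emph{almost every} function, or to be \emph{prevalent}, if it fails only on a Haar null set \cite{christensen,hsy}.

\begin{cor}\label{cor:haar}
For every Borel probability measure $\mu$ on $\mathcal{O}$, there are $f_0\in\mathcal{O}$ and a compact set $\mathcal{L}\subset\mathcal{O}$ with $\mu(\mathcal{L})>0$ such that $f_0+g$ is a counterexample to Eremenko's conjecture for all $g\in\mathcal{L}$.

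In particular, the counterexamples do not form a Haar null set.
\end{cor}
\begin{proof}
As $\mathcal{O}$ is a Polish space, some compact set $\mathcal{L}$ has positive measure. It is covered by finitely many closed sets of the form $\{g\colon\abs{g-g_0}\leq 1/2\text{ on the closed unit disc}\}$, so we may assume that it lies in one of them. Apply Theorem~\ref{thm:persistent} to
\[ M(r):=\max\{\abs{g(z)-g_0(z)}\colon g\in\mathcal{L},\ \abs{z}\leq r\}, \]
and set $f_0:=f-g_0$.
\end{proof}

We end by noting two limitations. Our criterion says nothing about orbits that leave the lanes, so it can only show that the conjecture fails for a given function. It therefore does not decide whether the set of \emph{functions} that satisfy the conjecture is a Borel subset of $\mathcal{O}$. Also, the formula in Theorem~\ref{thm:explicit} involves an integral, and we do not know whether there is an elementary counterexample.

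\end{document}
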